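\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\F{\mathbb F}
\def\CP{\mathbb{CP}}\def\PP{\mathbb P}
\def\U{\operatorname{U}}\def\SU{\operatorname{SU}}\def\PU{\operatorname{PU}}
\def\id{\operatorname{id}}\def\Ham{\operatorname{Ham}}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cG{\mathcal G}\def\cL{\mathcal L}
\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\Bb{\overline B}\def\eps{\varepsilon}\def\ssm{\smallsetminus}

\begin{document}

\title{Hamiltonian circle actions on projective spaces and closed balls need not be standard}
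\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd $n\geq 29$ we construct a Hamiltonian circle action on $\CP^n$, with its Fubini--Study form, that has $n+1$ fixed points and is not symplectically conjugate to a linear action. We do the same on the closed unit ball of $\C^n$. Both actions remain non-linearizable on a finite cyclic subgroup. We deduce that the Hamiltonian group of $\CP^n$ has maximal tori that are not conjugate.
\end{abstract}

\maketitle

\section{The main result}\label{sec:result}

We write $S^1=\R/\Z$. We give $\C^n$ its standard symplectic form $\omega$ and denote its closed unit ball by $\Bb$. The map
$$ j\colon \Bb\to\CP^n,\qquad z\mapsto\big[\sqrt{1-|z|^2}:z\big] $$
collapses the Hopf circles of the boundary sphere to the points of a hyperplane. We scale the Fubini--Study form so that $j$ is symplectic on the open ball. Through $j$, a symplectic action on $\Bb$ that is unitary near the boundary induces a symplectic action on $\CP^n$.

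\begin{Definition}
An action of a compact Lie group on $\Bb$, respectively $\CP^n$, is \textbf{linear} if it is given by a homomorphism to $\U(n)$, respectively $\PU(n+1)$. It is \textbf{linearizable} if a symplectomorphism of $\Bb$, respectively $\CP^n$, conjugates it to a linear action.
\end{Definition}

Karshon and Ziltener \cite{KZ} proved that a Hamiltonian action of a compact Lie group on a contractible symplectic manifold is symplectically conjugate to a linear action if its momentum map is proper. They also gave counterexamples on $\R^{2n}$ whose momentum maps are not proper. These are cotangent lifts of exotic smooth actions of non-abelian groups, and they are recognized by their fixed point sets. This leaves the two basic compact cases of the linearization problem, $\Bb$ and $\CP^n$. We show that linearization fails in both, already for the circle.

\begin{Theorem}\label{main}
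Let $n\geq29$ be odd. There exist a unitary circle action $\rho$ on $\C^n$ with distinct positive weights, and a Hamiltonian circle action $\rho^*$ on $\C^n$ that equals $\rho$ outside a compact subset of the open unit ball, with the following properties.
\begin{itemize}
\item[(i)] The action that $\rho^*$ induces on $\CP^n$ is not linearizable.
\item[(ii)] The restriction of $\rho^*$ to $\Bb$ is not linearizable.
\item[(iii)] Statements (i) and (ii) remain true when $\rho^*$ is restricted to a certain finite subgroup of $S^1$.
\item[(iv)] A homeomorphism with compact support in the open ball conjugates $\rho^*$ to $\rho$. In particular, $\rho^*$ has exactly $n+1$ fixed points on $\CP^n$.
\end{itemize}
\end{Theorem}

The proof is completed in Section~\ref{sec:proof}. We list some consequences first. In each of them $n\geq 29$ is odd.

\begin{Corollary}\label{cor:finite}
Each of $\CP^n$ and $\Bb$ has a symplectomorphism of finite order that is not symplectically conjugate to a unitary transformation.
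\end{Corollary}

\begin{Corollary}\label{cor:tori}
There is a Hamiltonian circle action on $\CP^n$ that preserves no compatible complex structure and does not extend to a toric action. Hence $\Ham(\CP^n)$ has a maximal torus of dimension less than $n$, and its maximal tori are not all conjugate.
\end{Corollary}

\begin{Corollary}\label{cor:proper}
There is a circle action on $\C^n$ that has a proper momentum map and is unitary outside a compact subset of the open unit ball, such that none of the linearizing symplectomorphisms provided by \cite{KZ} maps $\Bb$ onto itself.
\end{Corollary}

\begin{proof}[Proofs of Corollaries~\ref{cor:finite}, \ref{cor:tori} and~\ref{cor:proper}]
Corollary~\ref{cor:finite} restates part (iii) of the theorem.

Suppose that $\rho^*$ preserves a compatible complex structure on $\CP^n$. The first Chern class is $n+1$ times the positive generator, so by Kobayashi and Ochiai \cite{KO} this complex manifold is biholomorphic to projective space. We may choose the biholomorphism so that the circle lands in $\PU(n+1)$. The two invariant K\"ahler forms are cohomologous, and the equivariant Moser argument linearizes $\rho^*$. This contradicts (i). A toric action preserves a compatible complex structure \cite{De}, so $\rho^*$ does not extend to one. Every torus in $\Ham(\CP^n)$ has dimension at most $n$, and Corollary~\ref{cor:tori} follows.

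For Corollary~\ref{cor:proper}, the momentum map of $\rho^*$ is proper because the weights of $\rho$ are positive. A linear symplectic action that preserves $\Bb$ is unitary, so the claim follows from (ii).
\end{proof}

\begin{Remark}
We have not tried to minimize $n$, and we do not treat even $n$. Our obstruction uses the symplectic form to distinguish a character from its complex conjugate. We do not decide whether a diffeomorphism conjugates $\rho^*$ to $\rho$.
\end{Remark}

Here is an outline of the proof. We alter $\rho$ near one orbit whose stabilizer $H$ has order five. This changes a rank two summand of the normal bundle of the $H$-fixed set by the non-zero element $\theta$ of $\pi_8\U(2)$. To make the change we need an eight-parameter family of compactly supported $H$-equivariant symplectomorphisms of the normal space $V$ whose derivatives at the origin represent $\theta$.

The class $\theta$ is a commutator of commutators:
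$$\theta=\big\langle\langle e_1,e_3\rangle,\langle e_1,e_3\rangle\big\rangle,$$
where $e_k$ generates $\pi_k\U(2)$ and the brackets are Samelson products. A commutator vanishes once its two entries have disjoint supports, and we use this twice. In Section~\ref{sec:smooth} we separate the inner entries by equivariant diffeomorphisms of a sphere $S(W)$. In Section~\ref{sec:symplectic} we pass to $V=T^*W$ and push the outer entries towards two transverse Lagrangian subspaces. Section~\ref{sec:modify} turns the resulting family into a circle action for the standard symplectic form. Section~\ref{sec:bundle} shows that the change in the normal bundle is visible on a closed manifold.

Earlier work on this problem for $\CP^n$ gives positive results, of two kinds.
\begin{itemize}
\item[(i)] Some actions are known to be linearizable. These include toric actions, and circle actions whose fixed set consists of a point and one other component \cite{De}. They also include all Hamiltonian circle actions on $\CP^2$ \cite{Ka}. For finite groups in dimension four see \cite{Ch}.
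\item[(ii)] For circle actions with $n+1$ fixed points, Hattori \cite{Ha} proved that the weights are those of a linear action when $c_1$ is as for $\CP^n$. The work on the symplectic Petrie conjecture \cite{To,GS,JT,Li} determines weights, cohomology rings and Chern classes under weaker hypotheses. Theorem~\ref{main} shows that these invariants do not determine the action.
\end{itemize}
Petrie's exotic actions \cite{Pe} are smooth, not symplectic. Non-K\"ahler Hamiltonian actions \cite{To2,Wo} and non-conjugate maximal tori \cite{Ka2} were known on other manifolds. To our knowledge, no non-linearizable symplectic action on $\CP^n$ or $\Bb$ was known.

Several of our tools are classical. Cancelling commutators by separating supports is the idea behind G.~W.~Whitehead's nilpotence theorem \cite[Chapter X]{Wh}. Rank two bundles on projective spaces were built from homotopy groups of $S^3$ by Atiyah and Rees \cite{AR} and by Rees \cite{Re}. The role of equivariant normal bundles for smooth cyclic actions was studied by Schultz \cite{Sc}. Cotangent lifts of smooth actions are used in \cite{KZ}, and the argument with small fibres in Section~\ref{sec:modify} is Thurston's \cite{Th}.

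\section{Families and Samelson products}\label{sec:families}

Let $I=[0,1]$, and let $\cG$ be a Lie group or a group of diffeomorphisms of a manifold.

\begin{Definition}
For $k\geq1$, a \textbf{$k$-family} in $\cG$ is a smooth map $I^k\to\cG$, $x\mapsto f_x$, that equals the identity near $\partial I^k$. For diffeomorphisms, smoothness means that $(x,p)\mapsto f_x(p)$ is smooth. \textbf{Homotopies} of families are smooth and equal the identity near $\partial I^k$. If $\cG$ consists of compactly supported maps, the members of a family or homotopy must have supports in a common compact set.
\end{Definition}

Homotopy classes of $k$-families form a group $\pi_k\cG$ under pointwise composition. By the Eckmann--Hilton argument this operation agrees with concatenation and is commutative. For a Lie group, $\pi_k\cG$ is the usual homotopy group. Conjugating a family by an element that is isotopic to the identity in $\cG$ does not change its class.

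The \textbf{Samelson product} of a $k$-family $f$ and an $l$-family $g$ is the $(k+l)$-family
$$\langle f,g\rangle\colon (x,y)\mapsto f_xg_yf_x^{-1}g_y^{-1}.$$
Its class depends only on the classes of $f$ and $g$.

The next lemma is used in Propositions~\ref{smooth} and~\ref{homogeneous}.

\begin{Lemma}\label{disjoint}
Let $\cG$ be a group of diffeomorphisms, and let $f$ and $g$ be families in $\cG$ that are homotopic to families supported in a set $U$. Suppose that $\gamma(U)\cap U=\emptyset$ for some $\gamma$ that is isotopic to the identity in $\cG$. Then $\langle f,g\rangle$ is null-homotopic.
\end{Lemma}

\begin{proof}
We may assume that $f$ and $g$ are supported in $U$. The family $\gamma g\gamma^{-1}$ is homotopic to $g$ and is supported in $\gamma(U)$. It therefore commutes with $f$.
\end{proof}

We need the following published computations. Recall that $\pi_k\U(2)=\pi_kS^3$ for $k\geq2$. Let $e_1$ and $e_3$ generate $\pi_1\U(2)$ and $\pi_3\U(2)$, and let $\eta_k$ generate $\pi_{k+1}S^k\cong\Z/2$ for $k\geq3$.
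\begin{itemize}
\item[(a)] The class $\zeta:=\langle e_1,e_3\rangle$ is the non-zero element $\eta_3$ of $\pi_4\U(2)$ \cite{Bo}.
\item[(b)] The class $\langle e_3,e_3\rangle$ generates $\pi_6S^3\cong\Z/12$ \cite{Ja,Bo}.
\item[(c)] We have $\pi_5S^3=\{0,\eta_3\eta_4\}$, and $\eta_3\eta_4\eta_5$ has order two. Composition with $\eta_6\eta_7$ takes a generator of $\pi_6S^3$ to the non-zero element of $\pi_8S^3\cong\Z/2$ \cite[Chapter V]{Toda}.
\end{itemize}

\begin{Lemma}\label{theta}
The class $\theta:=\langle\zeta,\zeta\rangle$ is the non-zero element of $\pi_8\U(2)\cong\Z/2$.
\end{Lemma}

\begin{proof}
By (a) and the definition of the product, $\theta=\langle e_3,e_3\rangle\circ(\eta_3\wedge\eta_3)$. Since $\eta_3\wedge\eta_3=\eta_6\eta_7$, the lemma follows from (b) and (c).
\end{proof}

\section{Equivariant diffeomorphisms of a sphere}\label{sec:smooth}

Let $H\subset S^1$ be the subgroup of order five, and let $\sigma_k$ be its character $t\mapsto e^{2\pi ikt}$. Fix $l\geq6$ and consider the unitary representations
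$$W'=\sigma_1^{\oplus2}\oplus\sigma_2^{\oplus2}\oplus\sigma_2^{\oplus2},\qquad W''=\sigma_2^{\oplus l},\qquad W=W'\oplus W''.$$
The group $H$ acts freely on their unit spheres. Let $\cD$ be the group of $H$-equivariant diffeomorphisms of $S(W)$. We let $\U(2)$ act on $W$ through the summand $\sigma_1^{\oplus2}$, and so regard it as a subgroup of $\cD$.

The purpose of this section is to prove that $\zeta$ vanishes in $\pi_4\cD$. We begin by making a null-homotopy equivariant, at the price of letting it depend on a point of $S(W'')$.

\begin{Lemma}\label{parameter}
Let $c$ be a $k$-family in $\U(W')$ whose members commute with $H$, and suppose that $c$ is null-homotopic in $\U(W')$. For every sufficiently large power $r$ of $5$ there is a smooth map
$$I^k\times I\times S(W'')\to\U(W'),\qquad (x,t,u)\mapsto c_{x,t,u},$$
that equals $1$ for $x$ near $\partial I^k$ and satisfies
$$c_{x,0,u}=1,\qquad c_{x,1,u}=(c_x)^r,\qquad c_{x,t,hu}=h\,c_{x,t,u}\,h^{-1}\quad\text{for } h\in H.$$
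\end{Lemma}

\begin{proof}
The unit sphere $Y$ in $\sigma_2^{\oplus\infty}$ is a contractible free $H$-CW complex, and $S(W'')$ lies in one of its skeleta. We must extend a given equivariant map on $\partial I^{k+1}\times Y$ over $I^{k+1}$ times that skeleton. The target $\U(W')$ is a connected group, so it is a simple space and $H$ acts trivially on its homotopy groups.

An extension over the $0$-skeleton of $Y$ exists because $c$ is null-homotopic. Suppose that we have an extension over the $(d-1)$-skeleton, where $d\geq1$. The obstruction to extending over the $d$-skeleton, after a change on the $(d-1)$-cells, lies in $H^d(H;\pi_{d+k}\U(W'))$. This group is annihilated by $5$. The fifth power map of $\U(W')$ is equivariant and induces multiplication by $5$ on homotopy groups. So composing with it kills the obstruction, while replacing the family by its fifth power.

After finitely many steps we have a continuous solution. It is a section of a bundle over $I^{k+1}\times S(W'')/H$, and we can smooth it while keeping the boundary conditions. Taking further fifth powers gives solutions for all larger $r$.
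\end{proof}

\begin{Proposition}\label{smooth}
The image of $\zeta$ in $\pi_4\cD$ is zero.
\end{Proposition}

\begin{proof}
Represent $e_1$ and $e_3$ by families. With respect to the three summands of $W'$, define families
$$a=(e_1,\,e_1^{-1},\,1),\qquad b=(e_3,\,1,\,e_3^{-1}).$$
Their members commute with $H$. Both families are null-homotopic in $\U(W')$, because the three block inclusions $\U(2)\to\U(W')$ are homotopic. Choose $r$ so that Lemma~\ref{parameter} applies to both. Since $r$ is odd,
$$\langle a^r,b^r\rangle=(\langle e_1^r,e_3^r\rangle,1,1)$$
represents $r^2\zeta=\zeta$.

Let $c$ be $a$ or $b$, and let $0<\delta<1$. Choose a smooth function $\chi\colon I\to I$ that vanishes near $0$ and equals $1$ on $[\delta,1]$. For $(w',w'')\in S(W)$ put
$$g_{x,t}(w',w'')=\big(c_{x,\,t\chi(|w''|),\,w''/|w''|}\,w',\ w''\big),$$
which we read as $(w',w'')$ when $w''=0$. This map fixes $w''$ and is unitary in $w'$, so it belongs to $\cD$. We have $g_{x,0}=\id$, and $g_{x,1}=(c_x)^r$ where $|w''|\geq\delta$. Hence $g_{x,t}^{-1}\circ(c_x)^r$ is a homotopy from $c^r$ to a family supported in
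$$U_\delta=\{(w',w'')\in S(W)\mid |w''|\leq\delta\}.$$

The map
$$\varphi\colon W'\to W'',\qquad (z_1,\dots,z_6)\mapsto(z_1^2,z_2^2,z_3,z_4,z_5,z_6,0,\dots,0)$$
is equivariant and vanishes only at the origin. Project the vector field $(0,\varphi(w'))$ orthogonally to $S(W)$. The result is invariant, and along $S(W')$ it is normal to $S(W')$ and nowhere zero. Its flow for a short time is an element $\gamma\in\cD$ that moves $S(W')$ off itself. For small $\delta$ it moves $U_\delta$ off itself. Now apply Lemma~\ref{disjoint}.
\end{proof}

\section{Equivariant symplectomorphisms with prescribed derivatives}\label{sec:symplectic}

Let $V=W\otimes_\R\C$, with its standard Hermitian and symplectic structures. We write its points as pairs $(q,p)$ of vectors in $W$, and identify it with $T^*W$. Orthogonal maps of $W$ act unitarily on $V$. As a complex representation of $H\times\U(2)$, the space $V$ is $W\oplus\overline W$. So
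\begin{equation}\label{V}
V=V_1\oplus V_2\oplus V_3\oplus V_4,\qquad \dim_\C V=2l+12,
\end{equation}
where $H$ acts on $V_k$ through $\sigma_k$, and $V_1=\C^2$ is the standard representation of $\U(2)$.

Let $\cC$ be the group of symplectomorphisms of $V\ssm\{0\}$ that commute with $H$ and with multiplication by positive scalars. It contains $\U(2)$. Its elements preserve the radial primitive of the symplectic form. Hence isotopies in $\cC$ that start at the identity correspond to time-dependent invariant Hamiltonians on $V\ssm\{0\}$ that are homogeneous of degree two. Such Hamiltonians have complete flows, because the unit sphere is compact.

\begin{Proposition}\label{homogeneous}
The image of $\theta$ in $\pi_8\cC$ is zero.
\end{Proposition}

\begin{proof}
Represent $\zeta$ by a $4$-family $\zeta_x$ in $\U(2)$. By Proposition~\ref{smooth} there is a homotopy $f_{x,t}$ in $\cD$ with $f_{x,0}=\id$ and $f_{x,1}=\zeta_x$. Extend each $f_{x,t}$ to $W\ssm\{0\}$ by homogeneity of degree one, and take the cotangent lift
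$$\tilde f_{x,t}(q,p)=\big(f_{x,t}(q),\ ((df_{x,t})_q^{-1})^{\mathsf T}p\big).$$
This is a symplectomorphism of $\{q\neq0\}$ that commutes with $H$ and with positive scalars, and $\tilde f_{x,1}=\zeta_x$. The isotopy $t\mapsto\tilde f_{x,t}$ is generated by an invariant Hamiltonian $h_{x,t}$ that is linear in $p$ and homogeneous of degree one in $q$.

By compactness there is $\delta>0$ such that every $\tilde f_{x,t}$ maps the cone $\{|q|\geq|p|/2\}$ into the cone $\{|q|>\delta|p|\}$. Multiply $h_{x,t}$ by a smooth function of $|q|^2/(|q|^2+|p|^2)$ that equals $1$ on the latter cone and vanishes near $\{q=0\}$. The new Hamiltonian generates an isotopy $g_{x,t}$ in $\cC$ that agrees with $\tilde f_{x,t}$ on the former cone. Therefore $g_{x,t}^{-1}\circ\zeta_x$ is a homotopy from $\zeta$ to a family supported in
$$U=\{(q,p)\neq0\mid |q|\leq|p|/2\}.$$

Multiplication by $i$ on $V$ is the map $(q,p)\mapsto(-p,q)$. It is isotopic to the identity in $\cC$, and it moves $U$ off itself. By Lemma~\ref{disjoint}, $\theta=\langle\zeta,\zeta\rangle$ vanishes in $\pi_8\cC$.
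\end{proof}

Let $\cS$ be the group of all compactly supported symplectomorphisms of $V$, equivariant or not. The following proposition is the input for Section~\ref{sec:modify}. Part (a) will make our action exotic, and part (b) will keep the underlying symplectic manifold standard.

\begin{Proposition}\label{family}
Let $R$ be a unitary circle action on $V$ that extends the action of $H$. There is an $8$-family $\phi$ in $\cS$, whose members commute with $H$, with the following properties.
\begin{itemize}
\item[(a)] On a fixed neighbourhood of the origin, $\phi$ equals a family $A$ in $\U(2)$ that represents $\theta$.
\item[(b)] The map
$$\phi^R\colon(\R/\tfrac15\Z)\times I^8\to\cS,\qquad(\tau,x)\mapsto R_\tau\phi_xR_{-\tau},$$
is null-homotopic through smooth maps that equal the identity for $x$ near $\partial I^8$.
\end{itemize}
\end{Proposition}

\begin{proof}
Represent $\theta$ by a family $\theta_x$ in $\U(2)$. By Proposition~\ref{homogeneous} there is a homotopy in $\cC$ from the identity to $\theta_x$. Multiply its homogeneous Hamiltonian by a radial function that vanishes near the origin and equals $1$ outside the unit ball. The time one map $g_x$ of the new Hamiltonian is an equivariant symplectomorphism of $V$. It is the identity near the origin and equals $\theta_x$ outside a large ball. So $\alpha_x=g_x^{-1}\theta_x$ is a family in $\cS$ that commutes with $H$ and satisfies (a).

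Next we correct the class of $\alpha$ in $\pi_8\cS$. Conjugate $\alpha$ by a dilation and a translation to get a family $\psi$ supported in a small ball, chosen so that its five $H$-translates are disjoint and miss the origin. Each of the families $h\psi h^{-1}$, for $h\in H$, is homotopic to $\alpha$ in $\cS$, because the dilations, translations and unitary maps form connected groups. Their product $\psi'$ commutes with $H$, is the identity near the origin, and has class $5[\alpha]$. Hence $\beta=\alpha^5(\psi')^{-1}$ commutes with $H$ and is null-homotopic in $\cS$. It satisfies (a) because $5\theta=\theta$.

Homotopy classes of maps as in (b) form the group $\pi_8\cS\oplus\pi_9\cS$ under pointwise composition. Pulling back by the five-fold covering $\R/\Z\to\R/\frac15\Z$ is the identity on the first summand and is multiplication by $5$ on the second. If $\beta_{x,t}$ is a null-homotopy of $\beta$, then $R_\tau\beta_{x,t}R_{-\tau}$, with $\tau\in\R/\Z$, is a null-homotopy of the pullback of $\beta^R$. So $5[\beta^R]=0$. The family $\phi=\beta^5$ therefore satisfies both (a) and (b).
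\end{proof}

\section{Modifying a linear action}\label{sec:modify}

Put $\C^n=\C^5\oplus V$. By \eqref{V} we have $n=2l+17$, which can be any odd number $\geq29$. In this section we fix the following data.
\begin{itemize}
\item A unitary circle action $\rho$ on $\C^n$. It is the sum of an action on $\C^5$ under which $H$ acts trivially and an action $R$ on $V$ that extends the action of $H$.
\item A \textbf{tube} $\cU=(\R/\frac15\Z)\times I^8\times I$, with coordinates $(\tau,x,s)$, smoothly embedded in the open unit ball of $\C^5$ so that $\rho$ acts on it by translating $\tau$. By the slice theorem, tubes exist around every orbit in that ball whose stabilizer is $H$.
\end{itemize}
The action $\rho$ extends linearly to $\CP^n$, and $F=\PP(\C\oplus\C^5)\cong\CP^5$ is a component of the $H$-fixed set.

We first describe the invariant that we are going to change.

\begin{Definition}
Let a closed subgroup $\Gamma\subset S^1$ that contains $H$ act symplectically on a manifold, and let $Z$ be a $\Gamma$-invariant component of the $H$-fixed set. The normal bundle of $Z$ is the sum of the non-trivial isotypic parts of the tangent bundle along $Z$. It is a symplectic vector bundle. Choose an invariant compatible complex structure on it, and let $\nu(Z)$ be the subbundle on which $H$ acts through $\sigma_1$.
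\end{Definition}

Invariant compatible complex structures form a connected space. So $\nu(Z)$ is well defined up to isomorphism of $\Gamma$-equivariant complex vector bundles. For the linear action $\rho$ we have $\nu(F)=\cO(1)\otimes V_1$, and the differential of $j$ identifies its restriction to $\cU$ with $\cU\times V_1$.

\begin{Proposition}\label{construction}
There is a Hamiltonian circle action $\rho^*$ on $(\C^n,\omega)$ that equals $\rho$ outside a compact subset of the open unit ball and has the following properties.
\begin{itemize}
\item[(a)] A homeomorphism with compact support in the open ball conjugates $\rho^*$ to $\rho$.
\item[(b)] The $H$-fixed set of $\rho^*$ in $\Bb$ is mapped by $j$ onto a component $F^*$ of the $H$-fixed set in $\CP^n$, and $F^*$ is equivariantly diffeomorphic to $F$.
\item[(c)] The equivariant bundle $\nu(F^*)$ is obtained from $\cO(1)\otimes V_1$ by cutting along the face $\{s=1\}$ of $\cU$ and regluing by $R_\tau A_xR_{-\tau}$. Here $A$ is a family in $\U(2)$ that represents $\theta$.
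\end{itemize}
\end{Proposition}

\begin{proof}
Let $\phi$ be as in Proposition~\ref{family}. By part (b) of that proposition there is a smooth map $\cU\to\cS$, $y\mapsto\Psi_y$, that equals $\phi^R$ near the face $\{s=1\}$ and equals the identity near the other faces. All the $\Psi_y$ are supported in one closed ball $B_V\subset V$ centred at the origin. Define a diffeomorphism of $\cU\times V$ by
$$\Psi(y,v)=(y,\Psi_y(v)).$$
Near $\partial\cU\times V$ it commutes with $\rho$, because $\phi^R(\tau+t,x)=R_t\phi^R(\tau,x)R_{-t}$. So we get a smooth circle action $\rho'$ on $\C^n$ by setting
$$\rho'_t=\Psi\rho_t\Psi^{-1}\ \text{ on }\cU\times V,\qquad \rho'_t=\rho_t\ \text{ elsewhere}.$$
It equals $\rho$ outside $\cU\times B_V$. It covers the linear action on $\C^5$ and maps the fibres $\{z\}\times V$ symplectically to one another.

Write $\omega=\omega_{\C^5}+\omega_V$, and let $\lambda_V$ be the radial primitive of $\omega_V$, pulled back to $\C^n$. The one-form
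$$\beta=\int_0^1(\rho'_t)^*\lambda_V\,dt-\lambda_V$$
is supported in $\cU\times B_V$, and $d\beta$ restricts to zero on each fibre. Put $\omega_u=\omega+u\,d\beta$ for $u\in I$. Then $\omega_1$ is $\rho'$-invariant.

We may arrange that every $\omega_u$ is symplectic. Indeed, conjugate $\phi$ and all the $\Psi_y$ by the dilation $v\mapsto\eps v$. This does not change $A$. Under $(z,v)\mapsto(z,\eps v)$, the new form $\omega_u$ pulls back to
$$\omega_{\C^5}+\eps^2(\omega_V+u\,d\beta),$$
where $\beta$ is the old one-form. The form in parentheses is non-degenerate on the fibres. Its orthogonal complement to the fibres is a horizontal distribution that does not depend on $\eps$. On this distribution the first term dominates for small $\eps$, uniformly in $u$ and on the compact set $\cU\times B_V$. This proves the claim. For small $\eps$ the new set $\cU\times B_V$ also lies in the open unit ball.

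Moser's method gives a diffeomorphism $\kappa$, supported in $\cU\times B_V$, with $\kappa^*\omega_1=\omega$. We define $\rho^*_t=\kappa^{-1}\rho'_t\kappa$. This action preserves $\omega$, so it is Hamiltonian. It equals $\rho$ outside $\cU\times B_V$. It suffices to check (a), (b) and (c) for $\rho'$ and $\omega_1$.

For (a) we use the Alexander trick. Put $\phi_x^{(r)}(v)=r\phi_x(v/r)$ for $0<r\leq1$, and $\phi_x^{(0)}=\id$. This is an isotopy of $H$-equivariant homeomorphisms. Let $r(s)\in I$ be continuous, equal to $0$ near $s=0$ and equal to $1$ near $s=1$. The maps $R_\tau\phi_x^{(r(s))}R_{-\tau}$ define a homeomorphism $\Xi$ of $\cU\times V$ that commutes with $\rho$. The homeomorphism $\Psi\Xi^{-1}$ is the identity near $\partial\cU\times V$ and outside $\cU\times B_V$. Extended by the identity, it conjugates $\rho$ to $\rho'$.

The $H$-fixed set of $\rho'$ in $\C^n$ is the graph of the smooth function $\C^5\to V$ that equals $\Psi_y(0)$ on $\cU$ and zero elsewhere. Projection to $\C^5$ gives (b).

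The normal spaces of this graph are the tangent spaces of the fibres, on which $\omega_1$ equals $\omega_V$. Over $\cU$, the maps $(d\Psi_y)_0$ identify the normal bundle for $\rho$ with the normal bundle for $\rho'$, equivariantly and symplectically. Outside $\cU$ the two bundles are equal. These two identifications match except along $\{s=1\}$, where they differ by the unitary map $R_\tau A_xR_{-\tau}$. Taking the $\sigma_1$-parts gives (c).
\end{proof}

The next lemma is the criterion by which we detect non-linearizability in Section~\ref{sec:proof}.

\begin{Lemma}\label{splits}
Let $\Gamma\subset S^1$ be a finite subgroup that contains $H$. Suppose that $\rho^*|_\Gamma$ is linearizable on $\CP^n$ or on $\Bb$. Then $\nu(F^*)$ is a direct sum of two $\Gamma$-equivariant line bundles with the same first Chern class.
\end{Lemma}

\begin{proof}
A linear action of a cyclic group on $\CP^n$ lifts to a diagonalizable action on $\C^{n+1}$. Each component $Z$ of its $H$-fixed set is a projective subspace, and $\nu(Z)$ is a sum of bundles of the form $\cO(1)\otimes\chi$ for characters $\chi$. This proves the lemma for $\CP^n$.

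Now let a symplectomorphism $\kappa$ of $\Bb$ conjugate $\rho^*|_\Gamma$ to a unitary action. It preserves the characteristic foliation of the boundary, whose leaves are the Hopf circles. So it descends to a homeomorphism of $\CP^n$ that restricts to a diffeomorphism of the hyperplane $j(\partial\Bb)$. This homeomorphism takes $F^*$ to a component $Z$ of the $H$-fixed set of a linear action.

Both actions on $\Bb$ are unitary near the boundary. For such an action, the normal vectors of the $H$-fixed set at a boundary point are tangent to $\partial\Bb$. The normal bundle of the corresponding component in $\CP^n$ is the quotient of the normal bundle in $\Bb$ that identifies two such vectors when they have the same image in the tangent bundle of the hyperplane. The differential of $\kappa$ respects this identification. It therefore induces a continuous equivariant isomorphism between the symplectic normal bundles of $F^*$ and $Z$, and we conclude as before.
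\end{proof}

\section{A non-trivial bundle of rank two}\label{sec:bundle}

Write $F=\PP(\C^2\oplus\C^4)$, and let $\rho^0$ be the circle action on $F$ with weight $0$ on $\C^2$ and weight $5$ on $\C^4$. Let $\Gamma_m\subset S^1$ be the subgroup of order $5\cdot2^m$. Using $\rho^0$, we form the quotients
$$X=F/S^1,\qquad X_m=F/\Gamma_m .$$
The space $X$ is the join $\CP^1*\CP^3$, so it is homotopy equivalent to $\Sigma^3\CP^3$. Its free part is the connected $9$-manifold $\CP^1\times\CP^3\times(0,1)$. Let $c^0\colon X\to S^9$ collapse the complement of a cube in the free part. This map is an isomorphism on $H_9$. By Hopf's theorem it is, up to sign and homotopy, the projection to the top cell of $\Sigma^3\CP^3$.

Let $E$ be the rank two complex vector bundle on $S^9$ with clutching class $\theta$. The purpose of this section is to prove the following.

\begin{Proposition}\label{nontrivial}
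For all sufficiently large $m$, the pullback of $(c^0)^*E$ to $X_m$ is a non-trivial vector bundle.
\end{Proposition}

Let $\mathcal B$ be the $2$-completion of $B\U(2)$. We use two of its standard properties \cite{BK,Bou}. Its homotopy groups are those of $B\U(2)$ tensored with the $2$-adic integers. A map of CW complexes that is an isomorphism on $\F_2$-homology induces a bijection on homotopy classes of maps to $\mathcal B$.

\begin{Lemma}\label{essential}
The map $X\to\mathcal B$ defined by $(c^0)^*E$ is not null-homotopic.
\end{Lemma}

\begin{proof}
Let $h\colon S^5\to\CP^2$ be the attaching map of the top cell of $\CP^3$. Consider the cofibre sequence
$$\Sigma^3\CP^3\longrightarrow S^9\xrightarrow{\ \Sigma^4h\ }\Sigma^4\CP^2=S^6\cup_{\eta_6}e^8 .$$
The class $\theta$ is non-zero in $\pi_9\mathcal B$ by Lemma~\ref{theta}. If the lemma failed, $\theta$ would equal $f\circ\Sigma^4h$ for some $f\colon\Sigma^4\CP^2\to\mathcal B$.

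The restriction of $f$ to $S^6$ is an element of $\pi_6\mathcal B=\pi_5S^3=\{0,\eta_3\eta_4\}$ whose composite with $\eta$ vanishes. By fact (c) of Section~\ref{sec:families}, this restriction is zero. So $f$ factors through the projection to $S^8$. The composite $S^9\to\Sigma^4\CP^2\to S^8$ is a suspension of the attaching map of $\CP^3/\CP^1$. It is null-homotopic, because $\operatorname{Sq}^2$ vanishes on $H^4(\CP^3;\F_2)$. Hence $f\circ\Sigma^4h=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nontrivial}]
We have compatible maps $X_m\to X_{m+1}\to X$. If the proposition fails, the pullback is therefore trivial on every $X_m$.

The homotopy classes of trivializations over $X_m$ then form a torsor for the group $[X_m,\U(2)]$. This group is finite, because $X_m$ is a finite complex with the rational cohomology of $\CP^5$, and the homotopy groups of $\U(2)$ are finite in degrees other than $1$ and $3$. An inverse sequence of non-empty finite sets has a non-empty limit. So there is a compatible sequence of classes of trivializations, and the bundle is trivial on the mapping telescope $X_\infty$ of the $X_m$.

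The space $X_m$ is the double mapping cylinder of $\CP^1\leftarrow P_m\to\CP^3$, where $P_m$ is a circle bundle over $\CP^1\times\CP^3$. The map $P_m\to P_{m+1}$ has degree two on the fibres. By the Gysin sequences,
$$\varinjlim H_*(P_m;\F_2)=H_*(\CP^1\times\CP^3;\F_2).$$
By the Mayer--Vietoris sequences, $X_\infty\to X$ is then an isomorphism on $\F_2$-homology. So the map $X\to\mathcal B$ is null-homotopic, which contradicts Lemma~\ref{essential}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $m\geq1$ for which Proposition~\ref{nontrivial} holds. Put $N=5\cdot2^m$ and $\Gamma=\Gamma_m$.

\smallskip
\emph{The action.} Decompose
$$\C^{n+1}=\C\oplus\C^5\oplus V=\C^2\oplus\C^4\oplus V_1\oplus V_2\oplus V_3\oplus V_4 ,$$
and choose a unitary basis of each of these six blocks, with the standard bases on the first two. Extend $\rho^0$ to $\C^{n+1}$ by giving the blocks the weights $0,5,1,2,3,4$. Choose a diagonal matrix $K$ with integer entries in $[-n,n]$ such that, on each block, the entries are distinct and have sum zero. On the first two blocks take $(-n,n)$ and $(-n,n,-1,1)$. Define
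$$\rho_t=\rho^0_t\,\exp\big(2\pi it\,N(K+n)\big).$$
The first coordinate has weight zero, and the other weights are positive. The weights are distinct, because the six blocks have different residues modulo $N$. We regard $\rho$ as an action on $\C^n$. It agrees with $\rho^0$ on $\Gamma$.

The weights of $\rho$ on $\C^5$ are multiples of $5$, and one of them equals $5$. Choose a point $z$ in the open unit ball of $\C^5$ whose coordinates are all non-zero. Its stabilizer is $H$, both for $\rho$ and for $\rho^0$. Take thin tubes $\cU$ for $\rho$ and $\cU^0$ for $\rho^0$ that are centred at $z$ and have the orientation of $\C^5$. Let $\rho^*$ be the action that Proposition~\ref{construction} associates with $\rho$ and $\cU$. Part (a) of that proposition gives (iv). It remains to prove (iii), which implies (i) and (ii).

\smallskip
\emph{The normal bundle.} Let $\pi\colon F\to X_m$ be the quotient map. Let $X_m^\circ$ be the $10$-manifold $\pi(F\ssm(\CP^1\cup\CP^3))$. It contains the two tubes $\cU/\Gamma$ and $\cU^0/\Gamma$, each of the form $(\R/\frac1N\Z)\times I^9$. Projecting a tube to $I^9/\partial I^9$ and collapsing its complement gives a map $X_m\to S^9$. Call these maps $c$ and $c'$, respectively. The map $c'$ is the composite of $X_m\to X$ with $c^0$.

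The group $\Gamma$ acts on $V_1$ by scalars. So as a $\Gamma$-bundle, $\cO(1)\otimes V_1=\cL\otimes\C^2$, where $\cL$ is an equivariant line bundle and $\Gamma$ acts trivially on $\C^2$. On $V_1$, the map $R_\tau$ is a scalar multiple of $\exp(2\pi i\tau NK)$. The latter is a loop $\R/\frac1N\Z\to\SU(2)$, and it is contractible. The regluing map $R_\tau A_xR_{-\tau}$ of Proposition~\ref{construction}(c) is therefore $\Gamma$-equivariantly homotopic to $A_x$. Since $\theta=-\theta$, the direction of the regluing does not matter, and we obtain an isomorphism of $\Gamma$-bundles
\begin{equation}\label{nu}
\nu(F^*)\cong\cL\otimes\pi^*c^*E .
\end{equation}

\smallskip
\emph{The maps $c$ and $c'$ are homotopic.} The derivative of a tube along its core is a loop in the frame bundle of $X_m^\circ$. For our two tubes these loops are the images of the paths
$$\tau\mapsto d\rho_\tau(\mathbf e)\quad\text{and}\quad\tau\mapsto d\rho^0_\tau(\mathbf e^0),\qquad 0\leq\tau\leq1/N,$$
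where $\mathbf e$ and $\mathbf e^0$ are positively oriented frames at $z$. On $F$, the map $\rho_\tau$ is the composite of $\rho^0_\tau$ with $\exp(2\pi i\tau NK)$. The latter is a loop in $\SU(2)\times\SU(4)$. This group is simply connected, commutes with $\Gamma$, and preserves $F\ssm(\CP^1\cup\CP^3)$. Contracting the loop and joining $\mathbf e$ to $\mathbf e^0$ shows that the two loops of frames are homotopic.

In dimension ten, a homotopy of embedded circles can be deformed to an isotopy, and $\pi_1\operatorname{SO}(9)\to\pi_1\operatorname{SO}(10)$ is injective. So the two tubes are isotopic in $X_m^\circ$, and $c$ is homotopic to $c'$. By Proposition~\ref{nontrivial},
\begin{equation}\label{cE}
c^*E\ \text{ is a non-trivial bundle on }X_m .
\end{equation}

\smallskip
\emph{Conclusion.} Suppose that $\rho^*|_\Gamma$ is linearizable on $\CP^n$ or on $\Bb$. By Lemma~\ref{splits} and \eqref{nu},
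$$\pi^*c^*E\cong L_1\oplus L_2,$$
where $L_1$ and $L_2$ are $\Gamma$-equivariant line bundles on $F$ with the same first Chern class. The left side is pulled back from $S^9$, so this class is zero. Hence each $L_k$ is trivial as a line bundle.

The action of $\Gamma$ on $L_k$ is thus given by a cocycle with values in the group of maps $F\to\U(1)$. Because $F$ is connected and simply connected, this group is an extension of a real vector space by the constants. By averaging, the cocycle is cohomologous to a character of $\Gamma$. This character is trivial, because $\Gamma$ has fixed points in $F$ and acts trivially on the fibres of $\pi^*c^*E$ over them.

So $\pi^*c^*E$ has an invariant trivialization. This descends to a trivialization of $c^*E$, which contradicts \eqref{cE}.
\end{proof}

\end{document}
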